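\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bs}{\setminus}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Mod}{\operatorname{Mod}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\l}{\lambda}
\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}

\begin{document}
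\title[Higher connectivity]{Higher connectivity of strata of quadratic differentials over Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We lift a stratum of holomorphic quadratic or Abelian differentials with $n$ zeroes to the Teichm\"uller space in which the zeroes are marked, and show that the connectivity of its components grows linearly with $n$. The bound depends neither on the genus nor on the orders of the zeroes. It follows that the fundamental group of any projectivized stratum with enough zeroes is a framed mapping class group, and that the $K(\pi,1)$ conjecture of Kontsevich and Zorich, although false, holds in a linear range of degrees. We use the Abel-Jacobi map in low genus, and reduce to that case by surgeries on flat surfaces.
\end{abstract}
\maketitle

\section{Introduction}
Let $S$ be a closed oriented surface of genus $g\ge2$, let $\l=(k_1,\dots,k_n)$ be a partition of $4g-4$, and let $P\subset S$ be a set of $n$ points. A holomorphic quadratic differential is determined up to scale by its zeroes. The projective classes of differentials with zeroes of orders $k_1,\dots,k_n$ at the marked points therefore form a locus $Z_\l$ in the Teichm\"uller space $\T_{g,n}$ of $(S,P)$. We include squares of Abelian differentials in $Z_\l$. As in \cite{W1}, we write $\Q_\l$ for the stratum over $\T_g$, with the squares removed.

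A \textit{framing} is a homotopy class of line fields on $S\bs P$ which look like the horizontal foliation of $z^{k_i}dz^2$ near the $i$th point. Each point of $Z_\l$ determines a framing, so $Z_\l$ is a disjoint union of open and closed subsets $Z_\phi$, one for each framing $\phi$. The stabilizer of $\phi$ in the mapping class group of $(S,P)$ is the \textit{framed mapping class group} $\Mod[\phi]$.

Kontsevich and Zorich conjectured in \cite{KZ1} that components of strata of Abelian differentials over $\M_g$ are $K(\pi,1)$ spaces for groups commensurable with mapping class groups. Walker studied the first two homotopy groups of $\Q_\l$. She counts its components when there are $g$ simple zeroes, or when all orders are even and there are $g$ double zeroes \cite{W1}. For certain $\l$ she shows that $\pi_1(\Q_\l)$ maps onto the kernel of the Abel-Jacobi homomorphism $AJ_*:B_\l\to H_1(S,\Z)$, where $B_\l$ is the surface braid group of the weighted points, and she leaves the kernel of this surjection undetermined \cite{W2}. For Abelian differentials with $g\ge5$, Calderon and Salter prove that the monodromy group of a non-hyperelliptic component is $\Mod[\phi]$ \cite{CS}.

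More is known when there are many \textit{simple} zeroes. King and Qiu compute fundamental groups of meromorphic strata whose zeroes are all simple \cite{KQ,Q}. Salter proves that the monodromy of an Abelian stratum is injective if the multiple zeroes have total order sufficiently far below $g$ \cite{Sa}. Tosteson proves a homological $h$-principle in a range that grows with the number of simple zeroes \cite{T}. On the other hand, Chen, Huang, Qiu and Yu have disproved the conjecture of Kontsevich and Zorich: the principal stratum is not aspherical for any $g\ge3$ \cite{CHQY}.

We show that asphericity can fail only in degrees that grow with the number of zeroes, whatever their orders and however large the genus.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $d\ge-1$, let $g\ge2$, and let $\l$ be any partition of $4g-4$ into $n\ge C(d+2)$ parts. Then $Z_\phi$ is $d$-connected for every framing $\phi$.
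\end{theorem}

\begin{corollary}\label{cor:main}
Let $d\ge1$ and $n\ge C(d+2)$. Let $\mathcal C$ be a component of a projectivized stratum of holomorphic quadratic or Abelian differentials over $\M_g$, with $n$ zeroes and framing $\phi$. Then:
\begin{enumerate}
\item As an orbifold, $\mathcal C$ has $\pi_1(\mathcal C)\cong\Mod[\phi]$ and $\pi_j(\mathcal C)=0$ for $2\le j\le d$. In degrees at most $d$ its homology is that of $\Mod[\phi]$.
\item $\Mod[\phi]$ is of type $F_{d+1}$. In particular it is finitely presented.
\item Every component of $\P\Q_\l$ has fundamental group $\ker(AJ_*)$, and has $\pi_j=0$ for $2\le j\le d$.
\end{enumerate}
\end{corollary}

A linear range is the best possible. For the principal Abelian stratum with $g\ge7$ the group $\Mod[\phi]$ is not of type $F_n$ \cite[Theorem 1.2]{CHQY}, so $Z_\phi$ is not $(n-1)$-connected. Some lower bound on $n$ is also needed, because of the hyperelliptic components \cite{KZ,L} and the monodromy kernels of \cite{G}. We have not computed $C$, and we prove nothing about strata with few zeroes.

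Section \ref{sec:cx} treats the complexes of arcs and subsurfaces that we need. In Section \ref{sec:aj} we use the Abel-Jacobi map to prove the analog of Theorem \ref{thm:main} for differentials with poles, when $n$ is large compared with $g$. In Section \ref{sec:poles} we remove the restriction on $g$ by cutting along vertical strips. In Section \ref{sec:patch} we deduce that the low-degree homology of $Z_\phi$ comes from surfaces that contain a certain rigid piece. In Section \ref{sec:holo} we use this piece to contract them.

\section{Background}\label{sec:back}
We measure winding numbers in multiples of $\pi$. A space is $(-1)$-connected if it is nonempty. The letters $c$ and $\epsilon$ stand for positive absolute constants, which may change from one statement to the next.

We first recall the structure of a differential whose poles have order at least 3 (see \cite{St,BS,HKK}). A pole of order $m+2$ is surrounded by $m$ maximal horizontal half-planes and $m$ maximal vertical ones. A \textit{vertical strip} is a maximal flat strip of finite width whose vertical leaves run from pole to pole. There are finitely many strips. With finitely many exceptions, a vertical leaf that tends to a pole lies in a vertical strip or half-plane. The same holds horizontally. If we delete a smaller half-plane from each maximal one, we are left with a compact surface whose sides are alternately horizontal and vertical.

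\begin{definition}
A \textbf{type} $R$ is a compact oriented surface with corners, with finitely many interior zeroes of given positive orders, and a homotopy class of line fields having those singularities. The line field is alternately tangent and transverse to the sides, which are called horizontal and vertical accordingly. Each boundary circle has corners, and each component has nonempty boundary and a zero. We write $\Q(R)$ for the space of meromorphic quadratic differentials whose truncation is marked by $R$, up to isotopy, compatibly with the zeroes, the sides and the class of the line field.
\end{definition}

Period coordinates make $\Q(R)$ a complex manifold of dimension
$$D(R)=n-\chi(R),$$
where $n$ is the number of zeroes. The group $\C$ acts by scaling and rotation. If $R$ is connected with $b$ boundary circles, the quotient is the locus in $\T_{g,n+b}$ of differentials with the given framing, and it has the homotopy type of $\Q(R)$. Indeed, shifting the sides at one pole changes the winding numbers of the arcs that end there, so the line field of $R$ determines the marking of the sides up to a simultaneous shift.

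A \textit{vertical arc} in $R$ is an arc of winding number zero between horizontal sides which avoids the zeroes and is not parallel to a vertical side. A \textit{vertical system} $\a$ is a set of disjoint, non-isotopic vertical arcs. Cutting along it gives a type $R_\a$ with $D(R_\a)=D(R)-|\a|$. The vertical strips of a differential form such a system. Let $U_\a\subset\Q(R)$ be the open set on which every arc of $\a$ is represented by a strip. Replacing each of these strips by two half-planes forgets only its width and twist, and so gives a bundle
\begin{equation}\label{eq:cut}
(\R_{>0}\times\R)^\a\longrightarrow U_\a\longrightarrow\Q(R_\a).
\end{equation}
We use the same notation for horizontal systems.

Next we collect some topology. Given spaces $X_\s$ indexed by the simplices of a complex $K$, with maps $X_\s\to X_\tau$ for $\tau\subset\s$, we write $|X_\bullet|$ for the homotopy colimit.
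\begin{enumerate}
\item[(H1)] If $K$ is $d$-connected and each $X_\s$ is $(d-\dim\s)$-connected, then $|X_\bullet|$ is $d$-connected.
\item[(H2)] A Serre microfibration with $(d-1)$-connected fibers is $d$-connected. Submersions are microfibrations. So is $|X_\bullet|\to X$ when the $X_\s$ are open subsets of a manifold $X$; the fiber over $x$ is then the complex of those $\s$ with $x\in X_\s$. The same holds for diagrams indexed by posets. See \cite[Section 2]{GRW}.
\item[(H3)] Call a map \textit{$d$-acyclic} if its relative homology vanishes in degrees at most $d$ for every local system on the target. For $d\le1$ this is the same as $d$-connected. By the Hurewicz theorem, if a $d$-acyclic map factors through a $d$-connected space, its target is $d$-connected.
\item[(H4)] Let $L$ be a full subcomplex of $K$. Then $K$ is built from $L$ by attaching $\s*L_\s$ along $\partial\s*L_\s$, where $\s$ runs over the simplices with no vertex in $L$ and $L_\s$ is the part of the link of $\s$ in $L$. If each $L_\s$ is $(d-\dim\s-1)$-connected, then $(K,L)$ is $d$-connected.
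\end{enumerate}

Finally, we quote two theorems. A \textit{handle} is a one-holed torus containing no zeroes. The complex of disjoint handles is a retract of the complex of chains in \cite{HV}, which gives the first.

\begin{theorem}[Hatcher, Vogtmann]\label{thm:hv}
In a connected surface of genus $g$, the complex of disjoint handles is $\lfloor(g-3)/2\rfloor$-connected.
\end{theorem}

\begin{theorem}[Demailly \cite{D}]\label{thm:dem}
A compact analytic subset of dimension $s$ in a complex $n$-manifold has a neighborhood with a smooth exhaustion function whose Levi form has at least $n-s$ positive eigenvalues at every point.
\end{theorem}

\section{Complexes of Arcs and Subsurfaces}\label{sec:cx}
In this section we show that two complexes defined by winding number conditions are highly connected. An \textit{$(h,m)$-block} is a subsurface of genus $h$ with one boundary circle that contains exactly $m$ zeroes. The numbers in part (2) below come from a construction in Section \ref{sec:patch}.

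\begin{prop}\label{prp:cx}
Let $R$ be a connected type; in (2) it may also be a closed surface with a framing.
\begin{enumerate}
\item If the genus is at least $c(d+2)$, the complex $K(R)$ of vertical systems with connected complement is $d$-connected.
\item Suppose certain $(4,33)$-blocks are called good, and every $(21,65)$-block contains a good block. If the genus and the number of zeroes are at least $c(d+2)$, the complex of disjoint good blocks is $d$-connected.
\end{enumerate}
\end{prop}

The proof needs two lemmas. The first is a standard use of spare genus to correct winding numbers, as in \cite{CS}.

\begin{lemma}\label{lem:wind}
Let $W$ be a regular neighborhood of an arc $\delta$ together with two handles tethered to it, and suppose the line field is orientable on $W$. Then $\delta$ can be rerouted inside $W$ so that its winding number changes by any given even integer.
\end{lemma}
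\begin{proof}
A line field on a handle extends to the closed torus, where winding numbers of nonseparating curves are given by a homomorphism $H_1\to\Z$. So the two handles contain nonseparating curves $c_1,c_2$ of winding number zero. By the Poincar\'e-Hopf theorem a band sum $c_3$ of these has winding number $\pm2$. Reroute $\delta$ to cross $c_1$ once and miss $c_2$. By orientability the winding number changes by an even integer. Each Dehn twist about $c_3$ now changes it by $\pm2$.
\end{proof}

Call $W$ a \textit{thick arc} if, in addition, $\delta$ joins horizontal sides and has even winding number. Let $\K(R)$ be either the complex of disjoint thick arcs with connected complement, or the complex of disjoint $(21,65)$-blocks. We call its vertices \textit{objects}. The \textit{size} of $R$ is the genus in the first case, and the minimum of the genus and the number of zeroes in the second. Removing an object lowers the size by a bounded amount. So that links are again of this form, in the next lemma $R$ may have extra boundary circles, and its vertical sides need only have even winding number.

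\begin{lemma}\label{lem:obj}
If $R$ is connected of size at least $c(d+2)$, then $\K(R)$ is $d$-connected.
\end{lemma}
\begin{proof}
An object can be assembled from boundedly many parts, joined by any tree of tethers. For a block the parts are 21 handles and 65 zeroes. For a thick arc they are four handles and a vertical side. Indeed, the orientation character of the line field on a $(4,0)$-block is zero or dual to a simple closed curve, so it vanishes on a $(3,0)$-block. We reroute an arc parallel to the side through one of these three handles, to make it nonseparating, and tether the other two to it. This settles $d=-1$.

We continue by induction on $d$. Say a map is \textit{trivial} if it takes every $d$-sphere to a null-homotopic one. We must show that the identity of $\K(R)$ is trivial. For $c$ large, the inductive hypothesis applies to all the links below.

Let $\K^*$ be the complex of disjoint collections of objects and handles with connected complement. It is $d$-connected, by Theorem \ref{thm:hv} and (H4) applied to the subcomplex of handles. Now build $\K^*$ from $\K(R)$ instead. A handle $v$ cones off the $(d-1)$-connected complex $\K(R\bs v)$. A $p$-simplex of handles with $p\ge1$ has $(d-p)$-connected link, and does not affect $\pi_d$. Thus a map out of $\K(R)$ is trivial if it is trivial on every $\K(R\bs v)$. Also, by (H4), any $d$-sphere of blocks can be moved off a given zero. Repeating these two steps, it suffices to show that $\K(R')\to\K(R)$ is trivial, where $R'$ is obtained by deleting all the handles and zeroes needed for one object.

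Take a simplicial $d$-sphere in $\K(R')$, and draw its vertices so that adjacent ones are disjoint. Starting from one hole, or from a vertical side, we tether the remaining holes one at a time, and move the sphere off each tether by an argument from \cite{BFMWZ}. Let $t$ be a tether from a hole $b$ to the part already assembled. Let $v$ be the first vertex of the sphere that $t$ meets, and let $t'$ be the segment of $t$ from $b$ through its first passage across $v$. Pushing that portion of $v$ along $t'$ and over $b$ gives an object $v'$ which crosses $t$ fewer times. The neighbors of $v$ in the sphere lie in $L=\K(R'\bs(v\cup t'))$, which is $(d-1)$-connected and is joined to both $v$ and $v'$. Since $\{v,v'\}*L$ is $d$-connected, replacing $v$ by $v'$ does not change the homotopy class of the sphere. Eventually the sphere misses $t$, and we cut along $t$. When all the tethers are in place, the sphere lies in the star of the assembled object.
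\end{proof}

\begin{proof}[Proof of Proposition]
For (1), consider the complex of disjoint collections of vertical arcs and thick arcs with connected complement. By Lemma \ref{lem:obj} and (H4) it is $d$-connected. By Lemma \ref{lem:wind} we may choose a vertical arc inside each thick arc, and this defines a simplicial retraction onto $K(R)$. For (2), argue in the same way with good blocks and $(21,65)$-blocks.
\end{proof}

\section{The Abel-Jacobi Map}\label{sec:aj}
In this section we treat types with many more zeroes than handles. The idea that the Abel-Jacobi map is nearly a fibration underlies \cite{W1,W2,Sa}. To allow arbitrary orders we combine it with a local Lefschetz argument in the style of \cite{GM}.

\begin{theorem}\label{thm:aj}
Let $R$ be a connected type of genus $g$ with $n$ zeroes, and let $d\ge0$. If $n\ge3g+d+1$, then $\Q(R)$ is $d$-connected.
\end{theorem}

In genus zero there is one framing and every configuration carries a differential, so $\Q(R)$ is contractible. Let $g\ge1$, and fix a Riemann surface $M$ and poles $x_1,\dots,x_b$ on it. Let $\Delta\subset M^n$ be the divisor on which some $p_i=p_j$ or some $p_i=x_j$, and put $A=M^n\bs\Delta$. Define $f:M^n\to Jac(M)$ by $f(p)=\sum k_ip_i$. For $B\subset Jac(M)$ write $A_B=A\cap f^{-1}(B)$.

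\begin{lemma}\label{lem:aj}
If $B$ is a convex open set of sufficiently small diameter and $y\in B$, then $(A_B,A_y)$ is $(n-3g)$-connected.
\end{lemma}
\begin{proof}
Let $\Sigma\subset M^n$ be the set where the $p_i$ take at most $2g-2$ distinct values other than the $x_j$. It is analytic, of dimension at most $2g-2$, and disjoint from $A$. Near a point outside $\Sigma$, consider the vector fields that translate one cluster of coinciding points away from the $x_j$ in a local coordinate. They are tangent to $\Delta$. Their images under $df$ span, because the $k_i$ are positive and no nonzero holomorphic form vanishes at $2g-1$ points. A partition of unity therefore gives a connection for $f$ on $M^n\bs\Sigma$ which preserves $\Delta$.

Let $\psi$ be the function given by Theorem \ref{thm:dem} near $\Sigma$, and choose $a$ so that $N=\{\psi\le a\}$ is a compact neighborhood of $\Sigma$. If $B$ is small, lifting straight segments deforms $A_B\bs N$ into $A_y$ inside $A_B$, keeping $A_y\bs N$ fixed. So it suffices to show that $(Y,Y\bs N)$ is $(n-3g)$-connected, for $Y=A_y$ and for $Y=A_B$.

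Let $s$ be a section of a Hermitian line bundle with divisor $\Delta$, and let $\theta$ be a smooth function on $B$ tending to $-\infty$ at the boundary. Put
$$u=\log\|s\|^2+\kappa\psi+\theta\circ f .$$
A given disc in $(Y,Y\bs N)$ has its boundary outside $\{\psi\le a'\}$ for some $a'>a$. For large $t$, the part of the disc inside that set lies in
$$W=Y\cap\{\psi\le a',\ u\ge-t\},$$
which for generic $a'$ and $t$ is a compact manifold with corners. Fix $\kappa$ large before choosing $t$. On $\ker df$ the Levi form of $\theta\circ f$ vanishes, and that of $\log\|s\|^2$ is bounded. So at each point of $W$ the Levi forms of $\psi$ and $u$ are both positive on a complex subspace of $\ker df\cap\ker du$ of dimension $n-(2g-2)-g-1=n-3g+1$.

Apply Morse theory on $W$ to a small perturbation of $-\psi$, starting from the face $\psi=a'$. Cells arise from interior critical points, and from points of the face $u=-t$ at which $-d\psi=\mu\,du$ with $\mu>0$. The relevant Hessian is that of $-\psi$, or of $-\psi-\mu u$ restricted to the face. Its Levi form is negative on the subspace above, so its index is at least $n-3g+1$. Hence a disc of dimension at most $n-3g$ can be pushed out of $\{\psi<a'\}$.
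\end{proof}

\begin{proof}[Proof of Theorem]
The universal cover $\tilde A$ is contractible. Lift $f$ to $\tilde f:\tilde A\to\C^g$. By the lemma, $\tilde f^{-1}(y)\to\tilde f^{-1}(B)$ is $(d+1)$-connected for all small convex $B$ and all $y\in B$. The $d$th Postnikov sections of the spaces $\tilde f^{-1}(B)$ thus form a diagram of weak equivalences. By Quillen's Theorem B, each fiber of $\tilde f$ has the homotopy groups of the homotopy fiber through degree $d$. So every fiber is $d$-connected.

Now $\tilde A$ is a fiber of $\T_{g,n+b}\to\T_{g,b}$. By Abel's theorem, a point $p\in\tilde A$ carries a differential exactly when $\tilde f(p)$ lies in a certain coset of $H_1(M,\Z)$. Suppose $p,p'$ carry $q,q'$. Up to sign, their framings differ by the periods of $\frac1{2\pi i}d\log(q'/q)$. By the reciprocity law for differentials of the third kind \cite[Section 2.2]{GH}, this class is Poincar\'e dual to $\pm(\tilde f(p')-\tilde f(p))$. The points with a given framing therefore form exactly one fiber of $\tilde f$. So $\Q(R)/\C\to\T_{g,b}$ is a submersion with $d$-connected fibers, and (H2) finishes the proof.
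\end{proof}

\section{Strata with Poles}\label{sec:poles}
In this section we remove the genus from the hypothesis of Theorem \ref{thm:aj}.

\begin{theorem}\label{thm:poles}
If $R$ is a connected type with at least $c(d+2)$ zeroes, then $\Q(R)$ is $d$-connected.
\end{theorem}

Cutting along a nonseparating strip simplifies $R$ without losing any zeroes. The difficulty is that the set of differentials with no such strip can have real codimension one, so general position does not avoid it. The next lemma shows that it nevertheless behaves homologically like a set of high codimension. For any type $R$, possibly disconnected, let $N^v(R)\subset\Q(R)$ be the closed set of differentials with no vertical strips. Define $N^h(R)$ similarly.

\begin{lemma}\label{lem:N}
With any local coefficients, $H_c^j(N^v(R))=0$ for $j>D(R)$.
\end{lemma}
\begin{proof}
Let $N^v_{\b,w}(R)\subset N^v(R)$ be the subset on which the system of all horizontal strips is $\b$ and their widths are $w\in\R_{>0}^\b$. Having a given strip is an open condition. So the number of horizontal strips gives a finite filtration of $N^v(R)$ by closed sets, whose layers are topological disjoint unions over $\b$. By the Leray spectral sequence of $w$, it is enough to show that
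\begin{equation}\label{eq:N}
H^j_c(N^v_{\b,w}(R))=0\quad\text{for }j>D(R)-|\b|.
\end{equation}
We prove this and its mirror image together, by induction on $D(R)$.

Consider a differential with no horizontal strips. Consecutive horizontal half-planes are then glued along a ray, which starts at the last zero on the boundary of each. On the boundary of a half-plane, the distance between the first and last zeroes is the total width of the vertical strips entering it. Call this distance its \textit{gap}. If there are no vertical strips either, each component is a cone $z^kdz^2$ and $\Q(R)$ is a point. This proves \eqref{eq:N} for $\b=\emptyset$.

Otherwise, a point $q$ of $N^v_{\b,w}(R)$ is obtained from some $q'\in N^h(R_\b)$ by replacing pairs of half-planes with strips. Measure the twists $t\in\R^\b$ between last zeroes. At each vertical side of $R$ we see a stack of strips between two surviving half-planes, separated by rays of $q'$. Each ray lies in exactly one stack. We claim that $q$ has no vertical strips if and only if we can mark a point at distance $r\ge0$ along each ray so that:
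\begin{enumerate}
\item[(a)] the marked points in each stack are vertically aligned;
\item[(b)] each surviving half-plane has gap zero, and $r=0$ on its two rays.
\end{enumerate}
Given such points, the vertical lines through them cut off half-planes which leave no room at the poles for a vertical strip. Conversely, mark the points where the rays meet the boundaries of the maximal vertical half-planes. Then (a) holds, and if there are no vertical strips these half-planes abut, which is (b).

Conditions (a) and (b) are affine equations in $(r,t)$ whose constants are the gaps. They determine $t$ from $r$, and they determine $r$ from $t$ by working along each stack. The set $\Theta$ of allowed twists is therefore isomorphic to a closed convex subset of an orthant. Such a set is empty, compact, or homeomorphic to a closed half-space, so $H^j_c(\Theta)=0$ for $j>0$. Moreover $\Theta$ depends only on the system $\g$ of vertical strips of $q'$ and their widths $u$.

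Filter $N^v_{\b,w}(R)$ by $|\g|$, and project each layer to $u\in\R^\g_{>0}$. The fibers are $N^h_{\g,u}(R_\b)\times\Theta$. By induction, $H_c^j(N^v_{\b,w}(R))$ vanishes above degree $|\g|+(D(R_\b)-|\g|)=D(R)-|\b|$.
\end{proof}

\begin{proof}[Proof of Theorem]
We may assume $d\ge0$. Fix $d$ and $n$, and induct on $D(R)$. If the genus $g$ is at most $d$, or is too small for Proposition \ref{prp:cx}(1), then Theorem \ref{thm:aj} applies. Otherwise $K(R)$ is $d$-connected. For $\a\in K(R)$, the set $U_\a\simeq\Q(R_\a)$ is $d$-connected by induction. So $|U_\bullet|$ is $d$-connected by (H1).

The subsets of a vertical system $\s$ which have connected complement are the independent sets of the cographic matroid of its dual graph. If this matroid has rank $r$, they form an $(r-2)$-connected complex \cite{Bj}. Let $\Q^\circ\subset\Q(R)$ be the open set on which the system of all vertical strips has rank greater than $d$. By (H2), $|U_\bullet\cap\Q^\circ|\to\Q^\circ$ is $d$-connected.

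Filter the complement of $\Q^\circ$ by the number of vertical strips. The locus on which they form a given system $\s$ is an $\R^{2|\s|}$-bundle over $N^v(R_\s)$. By Lemma \ref{lem:N}, its compactly supported cohomology vanishes above degree
$$2|\s|+D(R_\s)=2D(R)-D(R_\s).$$
Every component of $R_\s$ contains a zero, and $\s$ has rank at most $d$, so $D(R_\s)\ge b_1(R_\s)\ge 2g-d>d$. By Poincar\'e duality, $\Q^\circ\to\Q(R)$ is $d$-acyclic. The $d$-acyclic map $|U_\bullet\cap\Q^\circ|\to\Q(R)$ factors through $|U_\bullet|$, and we apply (H3).
\end{proof}

\section{Patches}\label{sec:patch}
In this section we construct rigid pieces that can be glued into a zero, and show that the surfaces containing them carry the low-degree homology of $Z_\phi$. The surgeries are local, like those of \cite{EMZ,KZ}. Near a pole of order $k+4$ with zero residue, a differential is isometric to a cone of angle $(k+2)\pi$ with a disc removed. The residue condition is automatic when $k$ is odd. After truncating along a round circle and shrinking, we may therefore \textit{insert} the differential into another surface, in place of a small disc about a point of order $k$.

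This lets us split a zero of even order into eight zeroes of any given orders $k_1,\dots,k_8$ of the same parity. We need $\prod(z-z_i)^{k_i/2}dz$ to have zero residue at infinity for some distinct $z_i$. For even $k_i$ this always holds. For odd $k_i$ the residue is a nonconstant homogeneous polynomial in which each pure power of a $z_i$ appears, with a nonzero binomial coefficient. It is divisible by no $z_i-z_j$, so it vanishes somewhere off the diagonals.

For even $k,k'>2r$, define a differential $W(k,k';r)$ as follows. Slit the sphere with the form $z^{k/2-r}(z-1)^{k'/2-r}dz$ along the saddle connection $[0,1]$. Take $r$ planes with horizontal slits of the same length. Glue the $r+1$ sheets cyclically, attaching the lower edge of each slit to the upper edge of the next. The resulting quadratic differential has zeroes of orders $k$ and $k'$, and all its residues vanish. It can be inserted at a point of order $k+k'-4r$ together with $r$ regular points.

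Now take 33 positive orders of the same parity. Set one aside, and divide the rest into four groups of eight, with sums $s_1,\dots,s_4$.
\begin{enumerate}
\item Start with the square of a polynomial form on the sphere, having two zeroes, of orders $s_1+s_2-4$ and $s_3+s_4-12$.
\item Insert $W(s_1,s_2;1)$ at the first zero and a point of a separate flat torus. Insert $W(s_3,s_4;3)$ at the second zero and three regular points of the sphere. Do this so as to obtain a translation surface. It has genus 4 and one pole.
\item Split each of its four zeroes into eight, in very small discs.
\item Insert the result at one zero of a sphere with two zeroes and one pole, the other zero having the order that was set aside. Truncate along a round circle.
\end{enumerate}
We call the result a \textit{patch}. It can be inserted at a zero of order $\sum k_i-16>0$. It contains two disjoint parts that we will use in Section \ref{sec:holo}: the torus minus a round disc, $T$, and the truncated copy $W$ of $W(s_3,s_4;3)$, with its zeroes split.

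A $(4,33)$-block is \textit{good} if some diffeomorphism identifies it with a patch, respecting the orders and the homotopy class of the line field. We fix a patch and an identification for each good block.

\begin{lemma}\label{lem:good}
Every $(21,65)$-block contains a good block.
\end{lemma}
\begin{proof}
Some 33 of the zeroes have the same parity. The corresponding patch contains a $(4,0)$-block with orientable line field, so the winding numbers of a symplectic basis of that block are even. The given block contains a $(20,0)$-block with orientable line field. By Lemma \ref{lem:wind}, we may use sixteen of its handles to give a symplectic basis of the other four these same winding numbers. Tether these curves and the 33 zeroes together. The line field on the resulting block is determined up to homotopy by the orders and the eight winding numbers.
\end{proof}

If $\s$ is a set of disjoint good blocks in a closed surface or a type $R$, let $R/\s$ be obtained by collapsing each block to a zero. A good block is either orientable or collapses to a zero of odd order. So collapsing does not affect whether the line field is orientable, or whether a given orientation on $\partial R$ extends.

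We will consider various spaces $E$ of marked flat surfaces carrying a \textit{rigging}: finitely many chosen segments, leaves or points away from the zeroes. There may also be a condition on residues. In each case, if $\s$ is disjoint from the rigging, the same definition applied to the collapsed surface gives a space $E/\s$. Let $E_\s$ be the space of points of $E$ together with disjoint similar copies of the patches of $\s$, in the correct isotopy classes and missing the rigging. Replacing the copies by cones gives a weak equivalence
\begin{equation}\label{eq:patch}
E_\s\simeq E/\s,
\end{equation}
since to undo it we choose a small radius and a gluing angle for each patch, and the marking makes the angle a real number. Put
$$e(E)=\min\{j: H_j(E,|E_\bullet|)\ne0\}.$$
By \eqref{eq:patch}, a map that takes patches to patches, and is a weak equivalence before and after every collapse, induces an isomorphism of these relative groups. The same is true of a map from a homotopy colimit of such spaces.

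For $E=Z_\phi$ with no rigging we write $X_\s$ in place of $E_\s$. The result of this section is the following.

\begin{prop}\label{prp:patch}
Let $d\ge0$ and $n\ge c(d+2)$. Then:
\begin{enumerate}
\item $H_j(|X_\bullet|,\Z)\to H_j(Z_\phi,\Z)$ is onto for $j\le d$.
\item Some $1$-connected map to $Z_\phi$ factors through $|X_\bullet|$.
\end{enumerate}
\end{prop}

We prove this with three lemmas, in which the notion of type is slightly enlarged. A component without zeroes is allowed if it has one marked regular point. In the last two lemmas a boundary circle may also be a \textit{cylinder end}, with no corners and transverse line field. It stands for a double pole whose closed geodesics are not horizontal. By the \textit{ends} of $R$ we mean its vertical sides and its cylinder ends.

\begin{lemma}\label{lem:free}
If $R$ has $n$ zeroes, $m$ ends and no cylinder ends, then $e(\Q(R))\ge\epsilon n-cm$, with any local coefficients.
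\end{lemma}
\begin{proof}
Suppose $R$ is connected. Its poles have total order at most $3m$, so $4g-4\ge n-3m$. By Proposition \ref{prp:cx} and Lemma \ref{lem:good}, the complex of good blocks is $(\epsilon n-cm)$-connected. The type $R/\s$ has $n-32|\s|$ zeroes. So Theorem \ref{thm:poles}, \eqref{eq:patch} and (H1) show that $\Q(R)$ and $|\Q(R)_\bullet|$ are both $(\epsilon n-cm)$-connected, after adjusting the constants. In general the complex of good blocks is the join of those of the components of $R$. The pair $(\Q(R),|\Q(R)_\bullet|)$ is then the product of the corresponding pairs, and the estimates add.
\end{proof}

For $q\in\Q(R)$, let $\ell(q)\in\R^m$ record the total width of the horizontal strips arriving at each end. Thus $\ell=\sum w_bv_b$, where $b$ runs over the strips, $w_b$ is the width, and $v_b$ is the sum of the basis vectors of the two ends of $b$. We consider two situations. In the first, put $\rho=0$ and $V=\R^m$. In the second, the line field is given an orientation along $\partial R$, and $\rho(q)$ is the integral over $\partial R$ of the corresponding branch of $\sqrt q$. Then $\Im\rho=\sum\pm\ell_i$, with sign $+$ at the ends where the line field points outward, and we let $V\subset\R^m$ be the kernel of this linear form. In period coordinates $\rho$ is linear. It vanishes identically if the orientation extends over $R$, and otherwise it is a submersion.

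\begin{lemma}\label{lem:flux}
Let $\Omega$ be an open convex cone in $V$ on which the coordinate of each cylinder end is positive, and let
$$O=\{q\in\Q(R):\rho(q)=0,\ \ell(q)\in\Omega\}.$$
Let $E\to O$ be a map from a rigged space which takes patches to patches. Suppose that, before and after every collapse, it is a weak equivalence over each open subset of $O$. Then $e(E)\ge\epsilon n-cm$ with constant coefficients. If $\rho$ vanishes identically, this holds with any local coefficients.
\end{lemma}
\begin{proof}
Let $\cP$ be the poset of horizontal systems $\b$ such that $\sum_{b\in\b}w^0_bv_b\in\Omega$ for some positive weights $w^0$. Such a system meets every cylinder end, so $R_\b$ has none. For $q\in O$, the system of all horizontal strips is the largest $\b\in\cP$ with $q\in U_\b$. By (H2), $E$ is the homotopy colimit over $\cP$ of the spaces $E^\b$, in which a leaf in each strip of $\b$ is added to the rigging.

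Consider the cutting map $O\cap U_\b\to\Q(R_\b)$ of \eqref{eq:cut}. A strip of width $w$ and twist $t$ contributes $0$ or $\pm2(t+iw)$ to $\rho$, so the fibers are convex. If some strip has a nonzero contribution, then both signs occur, because $\b\in\cP$. In that case $\rho=0$ can be solved in every fiber. If no strip does, $\rho$ is pulled back from $\Q(R_\b)$. Once $\rho=0$, adding a large multiple of $w^0$ to the widths brings $\ell$ into $\Omega$. Thus $E^\b$ is equivalent, compatibly with patches, to $\Q(R_\b)$ or to its subset $\{\rho=0\}$.

Next, $\cP_{<\b}$ has no reduced homology below degree $|\b|-m-3$. If $\emptyset\in\cP$ and $\b\ne\emptyset$, it is a cone. If $\emptyset\notin\cP$, let $\Pi$ be the polytope of weights $w\ge0$ on $\b$ with sum 1 and $\pi(w)=\sum w_bv_b\in V$. It has dimension at least $|\b|-2$, and $\cP_{<\b}$ is the poset of its proper faces that meet $\pi^{-1}\Omega$. So $\cP_{<\b}\simeq\partial\Pi\cap\pi^{-1}\Omega$. This space maps properly to the convex set $\pi(\Pi)\cap\Omega$, and each fiber is convex or a sphere of dimension at least $|\b|-m-3$. The claim follows from the Vietoris-Begle theorem.

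Filtering the homotopy colimit by $|\b|$ now gives
\begin{equation}\label{eq:min}
e(E)\ge\min_{\b\in\cP}\big(e(E^\b)+\max(0,|\b|-m-2)\big).
\end{equation}
The type $R_\b$ has at most $m+2|\b|$ ends. If $\rho$ vanishes identically, Lemma \ref{lem:free} gives $e(E^\b)\ge\max(0,\epsilon n-c(m+2|\b|))$. For every $\b$, one of the two terms in \eqref{eq:min} is then at least $\epsilon n-cm$, with new constants. This proves the last statement of the lemma.

For the general case we need the estimate of Lemma \ref{lem:free}, with constant coefficients, for $\{\rho=0\}\subset\Q(R)$ when $R$ has no cylinder ends and $\rho$ is a submersion. Then $\rho$ is also a submersion on every $\Q(R)_\s$, since collapsing does not affect whether the orientation extends. The set $\{\Im\rho>0\}$ is $\ell^{-1}$ of an open half-space, so it satisfies the estimate by the case just proved. Using rotations and collars, so does the preimage of any closed half-plane or closed ray with vertex 0. Apply the Mayer-Vietoris sequence to
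$$\Q(R)=\{\Im\rho\ge0\}\cup\{\Im\rho\le0\},$$
and then to
$$\{\Im\rho=0\}=\{\rho\in\R_{\ge0}\}\cup\{\rho\in\R_{\le0}\}.$$
This gives the estimate for $\{\rho=0\}$, with a loss of 2.
\end{proof}

We now return to the closed surface. Let $F$ be the space of differentials with framing $\phi$, together with an embedded oriented horizontal segment $I$ that avoids the zeroes, marked by a fixed slit copy of $S$. A fiber of $F\to Z_\phi$ consists of a scale, a point of the universal cover of the unit tangent bundle of the punctured surface, and a length. Thus $F\simeq Z_\phi$.

Let $I^+$ and $I^-$ be the two edges of the slit. A vertical arc with ends on the slit is a \textit{flip} if both ends are on the same edge. A nonempty system $\a$ of vertical arcs is \textit{balanced} if it has no flips, or has flips on both edges. Let $F^\a$ be the space of points of $F$ with a chosen vertical leaf in each class of $\a$. The rigging consists of $I$ and these leaves.

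\begin{lemma}\label{lem:slit}
If $\a$ is balanced, then $e(F^\a)\ge\epsilon n-c|\a|$ with constant coefficients. If $\a$ has flips or $\phi$ is orientable, this holds with any local coefficients.
\end{lemma}
\begin{proof}
Cut along $I$ and the leaves. The result has $2|\a|$ vertical sides, and $I^\pm$ are divided into $2|\a|+2$ segments. Glue a horizontal half-infinite strip to each vertical side. The four segments at the endpoints of $I$ become two half-infinite slits, which we sew shut and call \textit{seams}. The other segments become horizontal lines, to which we glue half-planes. We obtain $q'\in\Q(R)$ for a type $R$ with $n$ zeroes and at most $2|\a|$ ends. A boundary circle with no lines gives a cylinder end. A component without zeroes is a plane or a cylinder. In each of these we add to the rigging a marked point inside the cut surface, which is a contractible choice.

Let $H_j$ be the length of the $j$th leaf, and let $a_j$ be the sum of the basis vectors of the ends containing its two sides. Let $h_i>0$ be the distance from the $i$th line to the boundary of its maximal half-plane, and let $b_i$ be the sum of the basis vectors of its two ends. Measuring the height of each end gives
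\begin{equation}\label{eq:height}
\ell(q')=\sum H_ja_j-\sum h_ib_i .
\end{equation}
Let $\Omega$ be the set of all such sums with $H_j,h_i>0$. It is a convex cone, open in its span, and positive at the cylinder ends.

A linear form that kills every $a_j$ and $b_i$ assigns a number to each vertical side. The numbers are opposite across a leaf, opposite along a line, and equal across a seam. If they are nonzero, their signs orient the line field along $I\cup\a$, which is possible exactly when $\a$ has no flips. So $\Omega$ is open in $V$, where we are in the first situation above if $\a$ has flips and in the second if not. In the second case $|I^+|-|I^-|=\pm\Re\rho(q')$, so $\rho(q')=0$. Thus $F^\a$ maps to $O$.

Conversely, a point of $F^\a$ over $q'$ is a choice of lines, seams and vertical sides in $q'$, such that the two sides of each leaf have equal length and $|I^+|=|I^-|$. Call it \textit{far} if the seams and vertical sides lie in the open maximal vertical half-planes and half-cylinders of $q'$. For far points all the conditions are linear equations and strict linear inequalities. The condition on the leaves is \eqref{eq:height}, which can be met because $\ell(q')\in\Omega$. The condition $|I^+|=|I^-|$ is automatic on $O$ if there are no flips, and otherwise can be met by moving the sides of a flip outward. The far points thus form an open subset of an affine bundle over $O$, with nonempty convex fibers.

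Finally, choose positive weights $w_j$ so that the flips on the two edges have the same total weight. Move both sides of the $j$th leaf outward at speed $w_j$, and the tips of the seams outward at a speed less than every $w_j$. This flow on $F^\a$ fixes $q'$, preserves the far points, and carries every compact set into them. So $F^\a\to O$ is a weak equivalence over every open set. The same argument applies after any collapse, and we conclude by Lemma \ref{lem:flux}.
\end{proof}

\begin{proof}[Proof of Proposition]
Almost every vertical leaf leaving $I$ returns to it. Since $|I^+|=|I^-|$, a surface with a flip on one edge has a flip on the other. So $F$ is covered by the open sets on which a given minimal balanced system is realized; such a system is a single arc or a pair of flips. An intersection of $p+1$ of these sets is equivalent to $F^\a$, for a balanced $\a$ with $|\a|\le2p+2$. Let $Y$ be the homotopy colimit of the spaces $|F^\a_\bullet|$ over the nerve. The map $Y\to F\simeq Z_\phi$ factors through $|X_\bullet|$, if we give each block of the slit surface the patch of its image in $S$. By Lemma \ref{lem:slit}, $H_j(F,Y)$ vanishes for
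$$j<\min_p\big(p+\max(0,\epsilon n-c(2p+2))\big),$$
and this bound grows linearly in $n$. This proves (1). If $\phi$ is orientable we may use local coefficients, and (2) follows as well.

Suppose $\phi$ is not orientable. The pairs of flips alone cover the open set $F'\subset F$ on which there is a flip, and over $F'$ we may again use local coefficients. So it remains to show that $F'\to F$ is 1-connected. Let $F\to F_0$ forget the length of $I$, keeping its initial point $v$ and its direction. Lengthening $I$ preserves the existence of a flip. Hence $F\simeq F_0$, and $F'$ is equivalent to its open image $F_0'$.

The orientation double cover is connected, and its straight line flow is minimal in any direction with no saddle connection. If there is no vertical saddle connection, some vertical leaf therefore joins the two lifts of $I$, and there is a flip. If there is no horizontal saddle connection and the ray from $v$ meets no zero, that ray passes close to $v$ in the opposite direction, and there is a flip once $I$ is long. So at each point of $F_0\bs F_0'$ one nonzero period is imaginary and another is real. This closed set lies in a countable union of submanifolds of codimension 2, and so $F_0'\to F_0$ is 1-connected.
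\end{proof}

\section{Holomorphic Strata}\label{sec:holo}
In this section we prove the main theorem. The remaining step is to contract a family of surfaces that all contain one patch. We do so by regarding the torus inside the patch as a pole.

\begin{lemma}\label{lem:null}
Let $d\ge0$ and $n\ge c(d+2)$, and let $B\subset S$ be a good block. Then $Z_\phi$ is nonempty, and every map $S^d\to X_B$ is null-homotopic in $Z_\phi$.
\end{lemma}
\begin{proof}
Let $Y$ be the space of points of $Z_\phi$ together with a similar copy of $T\subset B$, so that $X_B\to Z_\phi$ factors through $Y$. Choose a scale, rotate the copy into its original direction, and replace it by the exterior of a disc in the plane. This gives a differential of a connected type $R=S\bs T$, with $n$ zeroes and a single pole, of order 4 and residue $\rho=0$. To go back we choose a round circle about the pole. This choice is weakly contractible, as we see by enlarging the radius. Thus
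$$Y\simeq\Q_0:=\{\rho=0\}\subset\Q(R).$$
If $\phi$ is orientable, then $\Q_0=\Q(R)$ and Theorem \ref{thm:poles} finishes the proof.

Suppose $\phi$ is not orientable. Then neither is $S/B$, nor $R$. The type $R$ has a top side and a bottom side. Call a vertical system $\g=\{\g^+,\g^-\}$ with connected complement a \textit{flip pair} if $\g^+$ has both ends on the top and $\g^-$ has both ends on the bottom. The two strips contribute to $\rho$ with opposite signs. So $\Q_0\cap U_\g\to\Q(R_\g)$ has nonempty convex fibers, and $\Q_0\cap U_\g$ is $d$-connected by Theorem \ref{thm:poles}.

Flip pairs exist. There are two disjoint curves in $R$, with connected complement, which reverse the line field. If there is an odd zero, we get them by pushing curves across it. If not, we use that the mapping class group is transitive on nonzero classes mod 2. Tethering these curves to the top and bottom gives arcs of even winding number, which we correct by Lemma \ref{lem:wind}. In particular $Z_\phi$ is nonempty.

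It remains to deform the given sphere, inside $\Q_0$, into a single $U_\g$. Each of its surfaces contains a copy of $W$. Remove this copy and fill in its four boundary circles with cones. We get a family of connected surfaces with non-orientable line field and $\rho=0$, each with three marked regular points $u_1,u_2,u_3$ where the three planes of $W$ were attached. To reinsert $W$ we choose a small scale and a real gluing angle at $u_1$; the framing determines the other angles. On each surface, the marked positions of the $u_j$ range over the universal cover of a configuration space, which is contractible. We may therefore shrink $W$ and move the $u_j$, over the whole sphere at once, onto a horizontal line in one vertical half-plane. We may also prescribe the marking of this final position, that is, the classes of three disjoint paths from the $u_j$ to that half-plane.

Set the gluing angle at $u_1$ to zero, so that the first plane of $W$ is upright. The $j$th plane is then upright or upside down according to whether the line field is preserved or reversed along the loop through $W$ and the first and $j$th paths. Since the line field is not orientable, we can choose the paths so that the second plane is upside down and the third is upright.

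Now follow the vertical leaves through the midpoints of the slits. One rises from the bottom to the first slit, passes to the second plane, and returns to the bottom. Another descends from the top to the second slit, passes to the third plane, and returns to the top. Their classes $\g^-$ and $\g^+$ are the same at every point of the sphere, since the paths and the gluing angles are. The circle about $u_1$ meets only $\g^-$, and the circle about $u_3$ meets only $\g^+$, each once. So the complement is connected, $\g$ is a flip pair, and the sphere lies in $\Q_0\cap U_\g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $C\ge64$, and large compared with the constants above. Since $g>n/4$, Proposition \ref{prp:cx} shows that the complex of good blocks in $S$ is $d$-connected. The case $d=-1$ follows from Lemma \ref{lem:null}. We induct on $d$, for all $g$, $\l$ and $\phi$ at once.

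If $\s$ is a $p$-simplex, then $S/\s$ is a closed surface with $n-32(p+1)$ zeroes. This number is at least $C(d+1)$ if $p=0$, and at least $C(d-p+2)$ if $p\ge1$. By \eqref{eq:patch} and the inductive hypothesis, each $X_B$ is $(d-1)$-connected, and $X_\s$ is $(d-p)$-connected for $p\ge1$. Attach $(d+1)$-cells to each $X_B$ to make it $d$-connected. By Lemma \ref{lem:null}, the map to $Z_\phi$ extends over these cells. By (H1), the homotopy colimit of the new diagram is $d$-connected.

Thus $|X_\bullet|\to Z_\phi$ factors through a $d$-connected space. By Proposition \ref{prp:patch}(2), $Z_\phi$ is connected, and it is simply connected if $d\ge1$. By Proposition \ref{prp:patch}(1), its reduced homology vanishes through degree $d$. The Hurewicz theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Since $Z_\phi$ is connected, $\mathcal C$ is the orbifold $Z_\phi/\Mod[\phi]$. Since $Z_\phi$ is $d$-connected, (1) follows. The quotient of $Z_\phi$ by a suitable torsion-free subgroup of finite index is a smooth quasi-projective variety. It has the homotopy type of a finite complex, which gives (2). The braid group $B_\l$ acts freely on $Z_\l$, and $\P\Q_\l$ is the quotient of the part with non-orientable framing. Pushing the $i$th zero across a curve changes its winding number by $\pm k_i$, so $B_\l$ acts on the $H^1(S,\Z)$-torsor of framings by translation through $AJ_*$. The stabilizer of $Z_\phi$ is therefore $\ker(AJ_*)$, which gives (3).
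\end{proof}

The image of $AJ_*$ is $rH_1(S,\Z)$, where $r=\gcd(k_1,\dots,k_n)$. When $r$ is even, the orientable framings form a coset of $2H^1(S,\Z)$. So the case $d=0$ says that $\Q_\l$ has $r^{2g}$ components for odd $r$, and $r^{2g}-(r/2)^{2g}$ for even $r$. For $r=1$ and $r=2$ these are the numbers $1$ and $2^{2g}-1$ found in \cite{W1}.

\begin{thebibliography}{99}
\bibitem{Bj} A. Bj\"orner. \emph{The homology and shellability of matroids and geometric lattices.} In Matroid Applications, Cambridge Univ. Press, 1992, 226--283.

\bibitem{BS} T. Bridgeland, I. Smith. \emph{Quadratic differentials as stability conditions.} Publ. Math. IH\'ES 121 (2015), 155--278.

\bibitem{BFMWZ} K.-U. Bux, M. Fluch, M. Marschler, S. Witzel, M. Zaremsky. \emph{The braided Thompson's groups are of type $F_\infty$.} J. Reine Angew. Math. 718 (2016), 59--101.

\bibitem{CS} A. Calderon, N. Salter. \emph{Framed mapping class groups and the monodromy of strata of abelian differentials.} J. Eur. Math. Soc. 25 (2023), 4719--4790.

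\bibitem{CHQY} D. Chen, J. Huang, Y. Qiu, F. Yu. \emph{Non-asphericity of strata of Abelian differentials: fundamental groups and Smith theory.} arXiv:2612.02401.

\bibitem{D} J.-P. Demailly. \emph{Cohomology of $q$-convex spaces in top degrees.} Math. Z. 204 (1990), 283--295.

\bibitem{EMZ} A. Eskin, H. Masur, A. Zorich. \emph{Moduli spaces of Abelian differentials: the principal boundary, counting problems, and the Siegel-Veech constants.} Publ. Math. IH\'ES 97 (2003), 61--179.

\bibitem{GRW} S. Galatius, O. Randal-Williams. \emph{Homological stability for moduli spaces of high dimensional manifolds. I.} J. Amer. Math. Soc. 31 (2018), 215--264.

\bibitem{G} R. Giannini. \emph{Monodromy kernels for strata of translation surfaces.} arXiv:2307.12901.

\bibitem{GM} M. Goresky, R. MacPherson. \emph{Stratified Morse Theory.} Springer-Verlag, 1988.

\bibitem{GH} P. Griffiths, J. Harris. \emph{Principles of Algebraic Geometry.} Wiley, 1994.

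\bibitem{HKK} F. Haiden, L. Katzarkov, M. Kontsevich. \emph{Flat surfaces and stability structures.} Publ. Math. IH\'ES 126 (2017), 247--318.

\bibitem{HV} A. Hatcher, K. Vogtmann. \emph{Tethers and homology stability for surfaces.} Algebr. Geom. Topol. 17 (2017), 1871--1916.

\bibitem{KQ} A. King, Y. Qiu. \emph{Cluster exchange groupoids and framed quadratic differentials.} Invent. Math. 220 (2020), 479--523.

\bibitem{KZ1} M. Kontsevich, A. Zorich. \emph{Lyapunov exponents and Hodge theory.} arXiv:hep-th/9701164.

\bibitem{KZ} M. Kontsevich, A. Zorich. \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities.} Invent. Math. 153 (2003), 631--678.

\bibitem{L} E. Lanneau. \emph{Connected components of the strata of the moduli spaces of quadratic differentials.} Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008), 1--56.

\bibitem{Q} Y. Qiu. \emph{Moduli spaces of quadratic differentials: Abel-Jacobi map and deformation.} arXiv:2403.10265.

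\bibitem{Sa} N. Salter. \emph{Fundamental groups of strata of abelian differentials of low codimension.} arXiv:2509.25357.

\bibitem{St} K. Strebel. \emph{Quadratic Differentials.} Springer-Verlag, 1984.

\bibitem{T} P. Tosteson. \emph{Stable homology of strata of abelian differentials.} arXiv:2603.24563.

\bibitem{W1} K. Walker. \emph{Connected components of strata of quadratic differentials over Teichmuller space.} arXiv:0805.0434.

\bibitem{W2} K. Walker. \emph{Quotient groups of the fundamental groups of certain strata of the moduli space of quadratic differentials.} Geom. Topol. 14 (2010), 1129--1164.
\end{thebibliography}
\end{document}
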